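\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,enumitem}
\usepackage[margin=1.0in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\cc}{\mathbb C}
\newcommand{\rr}{\mathbb R}
\newcommand{\pp}{\mathbb P}
\newcommand{\ee}{\mathbb E}
\newcommand{\GG}{\mathbb G}
\newcommand{\id}{\mathrm{Id}}
\newcommand{\pcd}{\mathrm P(\cc^d)}
\newcommand{\Ud}{\mathcal U(d)}
\newcommand{\GL}{\mathrm{GL}_d(\cc)}
\newcommand{\PGL}{\mathrm{PGL}_d(\cc)}
\newcommand{\OO}{\mathcal O}
\newcommand{\F}{\mathcal F}
\newcommand{\alg}{\mathfrak a}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ii}{\mathrm i}
\newcommand{\eps}{\varepsilon}
\newcommand{\KY}{\delta_{\rm KY}}
\DeclareMathOperator{\tr}{tr}
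\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title[Density and dimension for quantum trajectories]{Density and dimension of the invariant measure\\ of quantum trajectories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A quantum system that alternates between a unitary evolution and a measurement with finitely many outcomes follows a Markov chain on complex projective space. It is now understood when this chain has a unique invariant measure. We determine the type and the dimension of that measure, in any finite dimension, for every informative measurement with invertible Kraus operators and almost every unitary evolution.

There are two regimes, separated by an explicit entropy threshold. Either the invariant measure has a density, or it is singular and the present state determines the entire past measurement record. In both regimes the measure is exact dimensional and its dimension is given by the Kaplan--Yorke formula. No transversality, separation or uniform contraction is assumed.
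\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Model.}
Let $d\geq2$. A \emph{measurement} is a tuple $(m_1,\dots,m_k)$ of $d\times d$ complex matrices with $\sum_\ell m_\ell^*m_\ell=\id$. Between two measurements the system evolves by a unitary matrix $u\in\Ud$, and we set
\[v_\ell=m_\ell u .\]
The \emph{quantum trajectory} is the Markov chain on the projective space $\pcd$ with kernel
\[\Pi(\hat x,\cdot)=\sum_{\ell=1}^k\|v_\ell x\|^2\,\delta_{v_\ell\cdot\hat x},\]
where $x$ is a unit vector on the line $\hat x$. The sequence of indices $\ell$ is the \emph{record}.

Maassen and K\"ummerer \cite{MK} identified dark subspaces as the obstruction to purification. Benoist, Fraas, Pautrat and Pellegrini \cite{BFPP} proved that irreducibility and purification imply uniqueness of the invariant measure. Benoist, Pellegrini and Szczepanek \cite{BPS} then classified the invariant measures without purification. In their description, an ergodic measure is assembled from a Haar measure inside the maximal dark subspaces and a stationary law on the set of these subspaces. The second ingredient is known only as the solution of a fixed point equation. Generically the dark subspaces are lines, so this ingredient is the whole invariant measure. The present article is about its geometry.

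Numerical studies of monitored qubits show fractal stationary distributions \cite{BJO,PGSY}. On the other hand, Benoist, Lill and Vogel \cite{BLV} obtain a density when the measurement is drawn afresh at each step from a continuous family. For a fixed measurement there is no such smoothing, since the law of the trajectory is finitely supported at every finite time. We show that a density nevertheless appears in the limit exactly when the record produces entropy faster than the measurement contracts volume.

\subsection{Assumptions.}
The measurement is fixed throughout, and we assume:
\begin{enumerate}[label={\rm(A\arabic*)}]
\item every $m_\ell$ is invertible;
\item no two of the $m_\ell$ are proportional;
\item one of them, say $m_1$, is not a multiple of a unitary matrix.
\end{enumerate}
Only (A1) is a real restriction. Proportional matrices can be merged without changing $\Pi$. If (A3) fails, the outcomes carry no information, $\cc^d$ is dark, and the invariant measures are described in \cite[Appendix~C]{BFPP}. Note that (A3) forces $k\geq2$.

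\subsection{Density or memory.}
Suppose the $v_\ell$ have no common invariant subspace other than $\{0\}$ and $\cc^d$. Then there is a unique density matrix $\rho$ with $\sum_\ell v_\ell\rho v_\ell^*=\rho$, and $\rho>0$. The stationary record gives a word $w=w_1\cdots w_n$ the probability
\[\pp(w)=\tr(v_w\rho v_w^*),\qquad v_w=v_{w_n}\cdots v_{w_1}.\]
We define
\[h=-\lim_{n\to\infty}\frac1n\sum_{|w|=n}\pp(w)\log\pp(w),\qquad
\Delta=-\sum_{\ell=1}^k\pp(\ell)\log\det(m_\ell^*m_\ell).\]
Under purification, the state of the stationary trajectory is a function of the past record (Section~\ref{sec:space}). We say that the state \emph{remembers the record} if this function is injective off a null set.

\begin{theorem}\label{thm:ac}
For Haar-almost every $u\in\Ud$, the kernel $\Pi$ has a unique invariant probability measure $\nu$, and the following are equivalent:
\begin{enumerate}[label={\rm(\roman*)}]
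\item $\nu$ is absolutely continuous with respect to the uniform measure on $\pcd$;
\item $(d+1)h>\Delta$;
\item the state does not remember the record.
\end{enumerate}
If they fail, $\nu$ is singular.
\end{theorem}

\subsection{Dimension.}
Let $\gamma_1\geq\dots\geq\gamma_d$ be the Lyapunov exponents of $v_w$ under $\pp$. Put $\lambda_q=\gamma_1-\gamma_q$. The \emph{Kaplan--Yorke dimension} \cite{KY} is
\[\KY=\sum_{q=2}^d\min\Big\{2,\ \frac{(h-2\lambda_2-\dots-2\lambda_{q-1})^+}{\lambda_q}\Big\}.\]

\begin{theorem}\label{thm:dim}
For Haar-almost every $u\in\Ud$, we have $\gamma_1>\dots>\gamma_d$ and
\[\lim_{r\to0}\frac{\log\nu(B(\hat x,r))}{\log r}=\KY\qquad\text{for $\nu$-almost every }\hat x.\]
\end{theorem}

In particular, both theorems hold for $u=e^{-\ii H}$ with almost every Hamiltonian $H$. By Fubini's theorem they also hold for almost every tuple with $\sum_\ell v_\ell^*v_\ell=\id$. Exceptional unitaries do exist (Section~\ref{sec:examples}), and the proof does not identify them.

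Absolute continuity for almost every parameter of an iterated function system goes back to Solomyak \cite{Sol}. Weights that depend on the position and on the parameter were treated by B\'ar\'any, Simon, Solomyak and \'Spiewak \cite{BSSS}, for uniformly contracting systems on the line satisfying a transversality condition. See \cite{Hol} for holomorphic systems. For independent letters, entropy methods give the dimension of Furstenberg measures on the line under a separation hypothesis \cite{HS}, and of self-similar and self-affine measures without one \cite{OAI,LPZ}. The entropy threshold for absolute continuity on the real projective line is treated in \cite{Bary}. These results do not cover quantum trajectories. Here the letters are dependent and their law varies with $u$. The maps do not contract uniformly, and they are not conformal when $d>2$.

\subsection{Outline of the proof.}
Both theorems follow from one dichotomy, Proposition~\ref{prop:dich}. The future record singles out a projection of $\pcd$ to $\cc^{q-1}$ for each $q$. Either the projected state determines the past, or its law is absolutely continuous.

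To prove this, we move $u$ along a curve $u(t)$. After coupling the records for different $t$, the state becomes a random curve, smooth on sets of nearly full measure. If the state does not determine the past, many of these curves pass through a typical point. Were their velocities to span the space, the theorem of De Philippis and Rindler \cite{DR} would give a density. However, the curves could be tangent.

Two steps deal with tangencies. First, curves with different pasts cannot be tangent to infinite order, even though their Taylor series need not converge (Proposition~\ref{prop:qa}). Second, we lift the curves to the space of all Taylor coefficients that they share. The dynamics forces the lifted velocities to span a bracket generating distribution (Lemmas~\ref{lem:fields} and~\ref{lem:span}). A hypoelliptic form of the De Philippis--Rindler theorem then applies. For Carnot groups this form is due to De Philippis, Marchese, Merlo, Pinamonti and Rindler \cite{DMMPR}. The passage from the dichotomy to the dimension follows Ledrappier and Young \cite{LY}.

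\subsection{Structure of the paper.}
Section~\ref{sec:flags} attaches flags to the past and to the future record. Section~\ref{sec:family} constructs the curve $u(t)$ and the Taylor series of these flags. Section~\ref{sec:qa} excludes tangency of infinite order, and Section~\ref{sec:crit} gives the criterion for absolute continuity. The dichotomy is proved in Section~\ref{sec:dich} and the two theorems in Section~\ref{sec:proofs}. Section~\ref{sec:examples} contains examples.

\section{Records and flags}\label{sec:flags}

\subsection{Admissible tuples}
Let $s_1(A)\geq\dots\geq s_d(A)$ be the singular values of $A\in\GL$, and let $\varkappa(A)=\max_j s_{j+1}(A)/s_j(A)$. If $\varkappa(A)<1$, let $\Phi(A)$ be the flag whose $j$-th space is spanned by the first $j$ left singular vectors. We identify a $j$-plane with its Pl\"ucker line in $\Lambda^j\cc^d$.

If $\|\Lambda^jA\,f\|\geq c\|\Lambda^jA\|\|f\|$, then the line of $\Lambda^jA\,f$ is within $\varkappa(A)/c$ of $\Phi(A)_j$. Hence, for $b$ in a compact subset of $\GL$,
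\begin{equation}\label{eq:sing}
\operatorname{dist}(\Phi(Ab),\Phi(A))+\operatorname{dist}(\Phi(bA),b\Phi(A))\leq C\varkappa(A).
\end{equation}
The \emph{big cell} is the set of flags spanned by the successive columns of a lower unitriangular matrix. The entries of that matrix serve as coordinates. For flags of row vectors we transpose these notions.

\begin{definition}
A tuple $b\in\GL^k$ is \emph{admissible} if the semigroup it generates is Zariski dense in $\PGL$, regarded as a real algebraic group.
\end{definition}

Admissibility is preserved by conjugation, transposition and taking adjoints. An admissible semigroup is irreducible on each $\Lambda^j\cc^d$, and its orbits in the flag variety are Zariski dense over $\rr$. It also contains a matrix whose eigenvalues have distinct moduli, because a Zariski dense subsemigroup of a real semisimple group contains a loxodromic element \cite[Chapter~6]{BQ}.

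\subsection{Probability space}\label{sec:space}
In the rest of this section $v=(v_\ell)$ is admissible. Let $\Sigma=\{1,\dots,k\}^{\mathbb N^*}$, with shift $\sigma$. We write the two-sided record as $(\alpha,\beta)\in\Sigma^2$, where $\alpha$ is the past read backwards and $\beta$ is the future. Its law $\pp$ is invariant under
\[\theta(\alpha,\beta)=(\beta_1\alpha,\sigma\beta).\]
Let $\pp^-$ and $\pp^+$ be the marginals, and put
\[A_n(\alpha)=v_{\alpha_1}\cdots v_{\alpha_n},\qquad B_n(\beta)=v_{\beta_n}\cdots v_{\beta_1}.\]
For a density matrix $\varrho$, let $\pp^\varrho$ be the law on $\Sigma$ with $\pp^\varrho(w)=\tr(v_w\varrho v_w^*)$. Thus $\pp^+=\pp^\rho$.

The normalized powers of a loxodromic element accumulate on matrices of rank one, so all dark subspaces are lines \cite[Section~5.2]{BPS}. By \cite[Theorem~1.1 and Proposition~2.2]{BFPP}, $\Pi$ has a unique invariant probability measure $\nu$. Moreover $B_n^*B_n/\tr(B_n^*B_n)$ converges almost surely to the projector onto a unit vector $\xi(\beta)$, and
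\begin{equation}\label{eq:RN}
\frac{\mathrm d\pp^\varrho}{\mathrm d\pp^+}=\frac{\langle\xi,\varrho\xi\rangle}{\langle\xi,\rho\xi\rangle}.
\end{equation}
The past is the future record of the admissible measurement $(\rho^{1/2}v_\ell^*\rho^{-1/2})_\ell$. Therefore $A_n\rho A_n^*/\tr(A_n\rho A_n^*)$ converges to the projector $\pi_{x(\alpha)}$ onto a unit vector $x(\alpha)$, and the law of $\beta$ given $\alpha$ is $\pp^{\pi_{x(\alpha)}}$. Since $\hat x(\ell\alpha)=v_\ell\cdot\hat x(\alpha)$, the process $\hat x\circ\theta^n$ is a stationary quantum trajectory, and $\hat x$ has law $\nu$.

The next lemma is our substitute for independence.

\begin{lemma}\label{lem:levy}
\begin{enumerate}[label={\rm(\roman*)}]
\item The measure $\pp$ is equivalent to $\pp^-\otimes\pp^+$. For every word $w$, the image of $\pp^\pm$ under $\tau\mapsto w\tau$ is absolutely continuous with respect to $\pp^\pm$.
\item Let $\psi$ be a measurable map from $\Sigma$ to a separable metric space. For $\pp^\pm$-almost every $\omega$, we have $\psi(\omega_1\cdots\omega_n\tau)\to\psi(\omega)$ in $\pp^\pm(\mathrm d\tau)$-probability. In particular, $\pp$ is ergodic.
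\end{enumerate}
\end{lemma}

\begin{proof}
By time reversal it suffices to treat $\pp^+$. We first show that the law of $\xi$ charges no hyperplane. Given $\beta_1,\dots,\beta_n$, the law of $\sigma^n\beta$ is of the form $\pp^\varrho$, and $\hat\xi(\beta)=B_n^*\cdot\hat\xi(\sigma^n\beta)$. If some hyperplane were charged, L\'evy's zero-one law would give density matrices $\varrho_n$ and hyperplanes $E_n$ with $\pp^{\varrho_n}(\xi\in E_n)\to1$. A limit point satisfies $\pp^\varrho(\xi\in E)=1$, so $\xi\in E\cup\ker\varrho$ almost surely by \eqref{eq:RN}. But the support of the law of $\hat\xi$ is invariant under each $v_\ell^*$, since $v_\ell\rho v_\ell^*>0$. It is therefore Zariski dense, a contradiction.

Thus all the densities \eqref{eq:RN} are almost surely positive, which gives (i). By compactness, $\sup_\varrho\pp^+(\langle\xi,\varrho\xi\rangle\leq\delta)\to0$ as $\delta\to0$. So for any $\varrho_n$ and any events $O_n$, $\pp^{\varrho_n}(O_n)\to0$ implies $\pp^+(O_n)\to0$. By martingale convergence, the law of $\psi$ given $\omega_1,\dots,\omega_n$ tends almost surely to $\delta_{\psi(\omega)}$. This gives (ii). Applied to a $\sigma$-invariant $\psi$, it shows that $\psi$ is constant.
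\end{proof}

\subsection{Limit flags}
We will need to vary the matrices while keeping $\pp$ fixed. The following argument is that of Guivarc'h and Raugi \cite{GR}, with Lemma~\ref{lem:levy} in place of independence.

\begin{proposition}\label{prop:flags}
Let $b$ be any admissible tuple, and form $A_n,B_n$ with $b$ in place of $v$. Almost surely, $\Phi(A_n(\alpha))$ converges to a flag $F(\alpha)$, and $\Phi(B_n(\beta)^T)^T$ converges to a flag of row vectors $G(\beta)$. They satisfy
\[F(\ell\alpha)=b_\ell F(\alpha),\qquad G(\ell\beta)=G(\beta)b_\ell .\]
The laws of $F_j$ and $G_j$ charge no hyperplane of $\Lambda^j\cc^d$. The Lyapunov exponents of $b$ under $\pp$ are distinct.
\end{proposition}

\begin{proof}
Fix $0<j<d$. By the Schauder--Tychonoff theorem there is a measurable family of probability measures $\mu_\alpha$ on the $j$-planes with $\mu_\alpha=b_{\alpha_1}\mu_{\sigma\alpha}$. Let $\bar\mu=\ee\mu_\alpha$. By Lemma~\ref{lem:levy}, almost surely
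\begin{equation}\label{eq:furst}
A_n(\alpha)\,c\,\bar\mu\to\mu_\alpha\quad\text{for every $c$ in the semigroup.}
\end{equation}
Let $c_0$ be loxodromic, with attracting $j$-plane $E$. The measures $c_0^N\bar\mu$ converge to a measure on the finitely many $c_0$-invariant planes. By Zariski density, some $c_1$ in the semigroup moves all these planes into the basin of $E$. Hence $\delta_E$ is a limit of measures $c_0^{N'}c_1c_0^N\bar\mu$.

Let $T$ be a limit point of $\Lambda^jA_n/\|\Lambda^jA_n\|$. The projective maps converge locally uniformly off $\ker T$. So \eqref{eq:furst} gives $\mu_\alpha=\delta_{TcE}$ whenever $TcE\neq0$. The lines $cE$ span $\Lambda^j\cc^d$. Thus $T$ has rank one, and its range $F_j(\alpha)$ does not depend on $T$. This proves that $\varkappa(A_n)\to0$ and $\Phi(A_n)\to F$, and gives the equivariance.

If the law of $F_j$ charged a hyperplane $H$, Lemma~\ref{lem:levy}(ii) would give hyperplanes $(\Lambda^jA_n)^{-1}H$ of mass tending to one. A limit hyperplane would contain the support, which is invariant. This contradicts irreducibility. The same arguments apply to $G$.

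By Lemma~\ref{lem:levy}(i), the pairing of $G_j(\beta)$ with a unit Pl\"ucker vector $f_j$ of $F_j(\alpha)$ is almost surely non-zero. So the Birkhoff sum $\log\|\Lambda^jB_nf_j\|$ differs from $\log\|\Lambda^jB_n\|$ by an amount bounded in $n$. Taking second differences in $j$, we obtain a Birkhoff sum of mean $\gamma_j-\gamma_{j+1}$ that equals $\log(s_j/s_{j+1})(B_n)+O(1)$. It tends to $+\infty$ almost surely, and such a sum has positive mean \cite{Kes}.
\end{proof}

\subsection{Triangular coordinates}\label{sec:tri}
Take $b=v$, so that $F_1=\hat x$. Let $S(\beta)$ be the upper unitriangular matrix whose first $j$ rows span $G_j(\beta)$ for each $j$. Let $g(\alpha,\beta)$ be the lower unitriangular matrix representing the flag $S(\beta)F(\alpha)$. Both exist almost surely. By equivariance, there is a lower triangular matrix $L(\beta)$, with diagonal part $D=\operatorname{diag}(D_1,\dots,D_d)$, such that
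\begin{equation}\label{eq:cocycle}
S(\sigma\beta)v_{\beta_1}=L(\beta)S(\beta),\qquad g\circ\theta=LgD^{-1}.
\end{equation}
The entries $z_q=g_{q1}$, for $2\leq q\leq d$, are affine coordinates of $\hat x(\alpha)$ in a chart depending on $\beta$. For $1\leq q\leq d$, let $\F_q$ be the $\sigma$-algebra generated by $(\beta,z_2,\dots,z_q)$, and let
\[H_q=H(\alpha_1\mid\F_q)\]
be the conditional entropy of the last outcome. Thus $H_1=h$. Since $L$ is triangular,
\begin{equation}\label{eq:Fq}
\theta^{-1}(\F_q\vee\alpha_1)=\F_q .
\end{equation}
If $H_d=0$, iterating \eqref{eq:Fq} shows that $\alpha$ is a function of $(\hat x,\beta)$. By Lemma~\ref{lem:levy}(i) it is then a function of $\hat x$ alone. The converse is clear, so the state remembers the record if and only if $H_d=0$.

\begin{lemma}\label{lem:livsic}
Let $\chi$ be a non-trivial Laurent monomial in the $D_i$ and $\overline{D_i}$ that equals $1$ on scalar matrices. If $\psi\colon\Sigma^2\to\cc$ is measurable and $\psi\circ\theta=\chi\psi$, then $\psi=0$ almost surely.
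\end{lemma}

\begin{proof}
Otherwise $\psi\neq0$ almost surely, by ergodicity. Draw $\alpha,\alpha'$ independently given $\beta$. Since $\chi$ depends only on $\beta$,
\[\frac{\psi(\alpha,\beta)}{\psi(\alpha',\beta)}=\frac{\psi(\theta^n(\alpha,\beta))}{\psi(\theta^n(\alpha',\beta))}.\]
The two points on the right each have law $\pp$, and their distance tends to zero. By Lusin's theorem the ratio tends to $1$ in probability. So $\psi$ depends only on $\beta$.

Put $\eta_j=D_1\cdots D_j$, and write $\chi=\prod_j\chi_j(\eta_j)$ with $\chi_j(z)=z^{p_j}\bar z^{q_j}$. Some $\chi_j$ with $j<d$ is non-trivial. Let $S_j$ be the exterior product of the first $j$ rows of $S$. By \eqref{eq:cocycle}, the product of $\eta_j$ over the first $|w|$ shifts of $w\beta$ equals $S_j(\beta)\,\Lambda^jv_w(e_1\wedge\dots\wedge e_j)$. Therefore
\[\psi(\beta)=\psi(w\beta)\prod_j\chi_j\big(S_j(\beta)\,\Lambda^jv_w(e_1\wedge\dots\wedge e_j)\big).\]
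Let $w$ run through the prefixes of a typical sequence. Along a subsequence, $\psi(w\beta)$ tends almost surely to a non-zero constant, by Lemma~\ref{lem:levy}(ii). We may also assume that the normalized vectors $\Lambda^jv_w(e_1\wedge\dots\wedge e_j)$ converge to vectors $f_j$. Hence $\psi=C\prod_{j<d}\chi_j(S_jf_j)$ almost surely.

Insert this in the last display with $w=\ell$. It follows that
\[\prod_{j<d}\chi_j\Big(\frac{S_j\,\Lambda^jv_\ell f_j}{S_jf_j}\Big)\]
is almost surely constant. The support of the law of $G$ is Zariski dense over $\rr$, so this function is constant on the flag variety. Moving $G_j$ in the pencil between $G_{j-1}$ and $G_{j+1}$ changes only the $j$-th ratio, and that ratio is constant or a M\"obius function on the pencil. If $\chi_j$ is non-trivial, the ratio is thus constant on generic pencils, hence constant. Then $f_j$ is an eigenvector of every $\Lambda^jv_\ell$, contradicting irreducibility.
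\end{proof}

\section{A one-parameter family of evolutions}\label{sec:family}

\subsection{Choice of the curve}
For $u_0,u_1,u_2\in\Ud$ and $t\in\cc$, set
\[\tau(t)=\operatorname{diag}(1,e^{\ii t},\dots,e^{\ii(d-1)t}),\qquad u(t)=u_0\tau(t)u_1\tau(t)u_2,\qquad v_\ell(t)=m_\ell u(t).\]
For real $t$, the matrix $u(t)$ is unitary. It is Haar distributed if the triple $(u_0,u_1,u_2)$ is.

\begin{lemma}\label{lem:adm}
For almost every triple, $v(t)$ is admissible for all but countably many $t\in\cc$.
\end{lemma}

\begin{proof}
For $c\in\GL$, the tuple $(m_\ell c)$ is conjugate to $(cm_\ell)$. The complex Zariski closure of the semigroup generated by the latter is a group. It contains $b=cm_1$ and the non-scalar matrix $s=m_1^{-1}m_2$.

Outside a countable union of proper subvarieties of $\GL$, the eigenvalues of $b$ are multiplicatively independent, and $s,s^{-1}$ have no zero entry in an eigenbasis of $b$. The closure then contains the diagonal torus, and its Lie algebra contains $sE_{11}s^{-1}$, which has no zero entry. So the closure is $\GL$. As $\Ud$ is Zariski dense, $u(0)$ almost surely avoids these subvarieties. Then so does $u(t)$ for all but countably many $t$.

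For such $c$, let $\mathfrak l\neq0$ be the Lie algebra of the real Zariski closure in $\PGL$. Both $\mathfrak l+\ii\mathfrak l$ and $\mathfrak l\cap\ii\mathfrak l$ are ideals. So either the tuple is admissible or $\mathfrak l$ is a real form. In the second case the adjoint traces are real, so $c$ belongs to
\[\mathcal Z=\{c: f(cm_1)\in\rr,\ f(cm_2)\in\rr\},\qquad\text{where } f(b)=\tr b\cdot\tr b^{-1}.\]

For any non-scalar $s$, the map $b\mapsto(f(b),f(bs))\in\cc^2$ is dominant. Indeed, choose a basis with $s_{21}(s^{-1})_{21}\neq0$, and take $b=b_0(\id+xE_{12})$ with $b_0$ diagonal. Then $f(b)=f(b_0)$, while $f(bs)$ has degree two in $x$. Consequently $\mathcal Z$ has real codimension at least two.

Suppose $t\notin\rr$ and $u_1$ has no zero entry. Then $(u_0,u_1,u_2)\mapsto u(t)\in\PGL$ is a submersion. To see this, let $\mathfrak u$ be the Lie algebra of $\Ud$. After translation, the image of the differential is $\tau^{-1}\mathfrak u\tau+\mathfrak u+u_1\tau\mathfrak u\tau^{-1}u_1^*$. The Hermitian parts of the first summand are all Hermitian matrices with zero diagonal, and those of the third are their conjugates by $u_1$. Only the scalars are orthogonal to both. So the semialgebraic set of such $(u_0,u_1,u_2,e^{\ii t})$ with $u(t)\in\mathcal Z$ has dimension at most $3\dim\Ud$. Its fibre over almost every triple is finite.

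For real $t$, by analyticity it suffices to know that $f(um_1)$ is not real for all unitary $u$. If it were, then $f(um_1)=f(u(m_1^*)^{-1})$ on $\Ud$, hence on $\GL$. This says $f(b)=f(bs)$ with $s=(m_1^*m_1)^{-1}$, which is non-scalar by (A3). That contradicts dominance.
\end{proof}

It follows from Fubini's theorem that $v$ is admissible for almost every $u\in\Ud$.

The matrix $g$ of Section~\ref{sec:tri} is a rational function $g(F,G)$ of two flags. If $K_i$ is the annihilator of $G_i$, then $g_{i+1,i}$ records the line $F_i\cap K_{i-1}$ modulo $K_{i+1}$. Hence, if $F_i\neq F_i'$, then $g_{i+1,i}(F,G)\neq g_{i+1,i}(F',G)$ for generic $G$.

Let $F^\ell$ be the column flag of $m_\ell u_0$, and $G^0$ the row flag of $u_2$. By (A2), generically $F_i^\ell\neq F_i^{\ell'}$ for $\ell\neq\ell'$ and $0<i<d$. So, for almost every triple, the leading principal minors of $u_1$, $u_2$ and all the $u_2m_\ell u_0$ are non-zero, and
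\begin{equation}\label{eq:sep}
g_{i+1,i}(F^\ell,G^0)\neq g_{i+1,i}(F^{\ell'},G^0)\qquad(\ell\neq\ell',\ 0<i<d).
\end{equation}
Until the end of Section~\ref{sec:dich} we fix a triple with these properties and that of Lemma~\ref{lem:adm}. We also fix a compact interval $J\subset\rr$ on which $v(t)$ is irreducible. Countably many such intervals cover almost all of $\rr$.

For $t\in J$, let $\pp_t$ be the law of the record. The stationary density matrix $\rho(t)$ is smooth on $J$, since it belongs to a simple eigenvalue. The vector $(v_w\rho^{1/2})_{|w|=n}$ is obtained by applying $n$ isometries to $\rho^{1/2}$. Telescoping gives
\begin{equation}\label{eq:TV}
\sum_{|w|=n}|\pp_t(w)-\pp_{t'}(w)|\leq Cn|t-t'|\qquad(t,t'\in J).
\end{equation}

\subsection{Taylor series of the flags}\label{sec:taylor}
We treat the past. Everything in this subsection holds for the future, with $B_n^T$ in place of $A_n$. Put $r_n=n^{-13}$.

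\begin{definition}
A pair $(t,\alpha)\in J\times\Sigma$ is \emph{$N$-tame} if, for all $n\geq N$, all $j$, and all complex $t'$ with $|t'-t|\leq r_n$,
\[\|\Lambda^jA_n(t')-\Lambda^jA_n(t)\|\leq n^{-3}\|\Lambda^jA_n(t)\|,\qquad \varkappa(A_n(t))\leq e^{-n/N},\]
and if $\lim_n\Phi(A_n(t))$ lies in the big cell with coordinates bounded by $N$. It is \emph{tame} if it is $N$-tame for some $N$.
\end{definition}

\begin{lemma}\label{lem:tame}
For almost every $t\in J$ and $\pp_t^-$-almost every $\alpha$, the pair $(t,\alpha)$ is tame.
\end{lemma}

\begin{proof}
Only the first inequality does not follow from Proposition~\ref{prop:flags}. Each minor of $A_n$ is a polynomial in $e^{\ii t}$ of degree $O(n)$. Call $(t,\alpha)$ $n$-bad if some minor, not identically zero, has a root within $n^{-8}$ of $e^{\ii t}$. For a fixed word, the $n$-bad values of $t$ have measure $O(n^{-7})$.

Cut $J$ into intervals of length at most $n^{-4}$, and on each replace $\pp_t^-$ by its value at the midpoint. By \eqref{eq:TV}, the $n$-bad set has $\mathrm dt\,\mathrm d\pp_t^-$-measure $O(n^{-3})+O(n^4n^{-7})$. This is summable. If $(t,\alpha)$ is not $n$-bad, every minor changes by a factor $1+O(n\cdot n^{-5})$ on the disc of radius $r_n$. The Borel--Cantelli lemma concludes the proof.
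\end{proof}

Let $(t,\alpha)$ be $N$-tame. On the disc $|t'-t|\leq r_n$, define the holomorphic flag
\[F^{(n)}(t')=A_n(t')A_n(t)^{-1}\Phi(A_n(t)).\]
By tameness and the estimate preceding \eqref{eq:sing}, it is within $C\varkappa(A_n(t))$ of $\Phi(A_n(t'))$ and within $Cn^{-3}$ of $\Phi(A_n(t))$. For $n\geq n_0(N)$ it therefore stays in a fixed compact part of the big cell. In coordinates, \eqref{eq:sing} gives
\begin{equation}\label{eq:cauchy}
|F^{(n+1)}(t')-F^{(n)}(t')|\leq C_N\varkappa(A_n(t))\qquad(|t'-t|\leq r_{n+1}).
\end{equation}
The right side is exponentially small and the radius only polynomially small. By Cauchy's estimates, each Taylor coefficient of $F^{(n)}$ at $t$ converges exponentially fast. We obtain a flag $F_t(\alpha)$ over the ring of formal series
\[\OO=\cc[[\zeta]],\qquad\zeta=t'-t .\]
The second term of \eqref{eq:sing} gives in the same way $F_t(\ell\alpha)=v_\ell(t+\zeta)F_t(\alpha)$ when both pairs are tame. Consequently $S,g,L,D$ extend almost surely to matrices over $\OO$, and \eqref{eq:cocycle} remains true.

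We now realize all the laws $\pp_t^-$ on one space. Let $U=(U_n)$ be independent and uniform on $[0,1]$. Given $\alpha_1,\dots,\alpha_{n-1}$, cut $[0,1]$ into $k$ consecutive intervals whose lengths are the conditional $\pp_t^-$-probabilities of the next letter. Let $\alpha_n$ be the index of the interval containing $U_n$. This defines a sequence $\alpha(t,U)$ of law $\pp_t^-$.

\begin{proposition}\label{prop:whitney}
There are measurable sets $E_N$ of pairs $(t,U)$, whose union has full measure, with the following property. For each $N$ and $U$, there is a smooth map from $\rr$ to the big cell whose Taylor series at every $t$ with $(t,U)\in E_N$ is $F_t(\alpha(t,U))$.
\end{proposition}

\begin{proof}
For almost every $(t,U)$, the pair $(t,\alpha(t,U))$ is tame and no $U_n$ is a cut point. Also, for large $n$, $U_n$ is at distance at least $n^{-2}$ from the cut points. By tameness, the cut points of step $n+1$ move by $O(n^{-3})$ when $t$ moves by at most $r_n$ and the first $n$ letters are kept. The finitely many early steps are handled by continuity. Hence, for all large $n$, the first $n$ letters of $\alpha(t',U)$ and $\alpha(t,U)$ agree whenever $t'\in J$ and $|t'-t|\leq r_n$. Let $E_N$ be the set where this holds for $n\geq N$ and the pair is $N$-tame.

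Let $(t,U),(t',U)\in E_N$ with $t'\neq t$ close to $t$. Take $n$ maximal with $|t'-t|\leq r_n/4$. The approximants $F^{(n)}$ based at $t$ and at $t'$ use the same word, so both are exponentially close to the same flag $\Phi(A_n(\cdot))$ on the disc of radius $r_n/2$ around $t'$. Thus each coefficient of $F_{t'}$ equals the corresponding Taylor coefficient at $t'$ of the approximant based at $t$, up to $O(|t'-t|^M)$ for every $M$.

By \eqref{eq:cauchy}, each derivative of that approximant is bounded on the disc of radius $r_n/2$ around $t$, by a constant depending only on $N$ and on the order. Taylor's formula now gives Whitney's compatibility conditions of all orders, with uniform constants. They pass to the closure, and Whitney's extension theorem \cite{Whi} provides the smooth map.
\end{proof}

\section{Tangencies have finite order}\label{sec:qa}

For two pasts and one future, define the relative position
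\[R(\alpha,\alpha',\beta)=g(\alpha,\beta)^{-1}g(\alpha',\beta).\]
It is a lower unitriangular matrix over $\OO$. The next proposition is a quasi-analyticity statement. It is in the spirit of Gonchar's uniqueness theorems for functions with fast rational approximation, but we start from vanishing at a single point.

\begin{proposition}\label{prop:qa}
For almost every $t_0\in J$ there are sets $\Sigma^\pm$ of full $\pp_{t_0}^\pm$-measure with the following property. Let $\alpha,\alpha'\in\Sigma^-$ and $\beta\in\Sigma^+$ be such that $R$ is defined at $t_0$. If $\alpha_1\neq\alpha_1'$, then none of the series $R_{i+1,i}$ is zero.
\end{proposition}

\begin{proof}
Fix $t_0$ such that $v(t_0)$ is admissible and almost all pasts and futures are tame. In this proof the law $\pp=\pp_{t_0}$ stays fixed. For $t\in\cc$, let $\gamma_j(t)$ be the Lyapunov exponents of $v(t)$ under $\pp$. Each sum $\gamma_1+\dots+\gamma_j$ is finite and subharmonic, as a decreasing limit of subharmonic functions. By Lemma~\ref{lem:adm} and Proposition~\ref{prop:flags},
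\[\lambda(t)=\min_j\,(\gamma_j(t)-\gamma_{j+1}(t))\]
is positive outside a countable set.

Let $\Sigma^\pm$ consist of the sequences that are tame at $t_0$, have the correct frequency for every word, and realize the exponents $\gamma_j(t)$ at $t_0$ and at almost every $t\in\cc$. These sets have full measure by Fubini's theorem.

Suppose $R_{i+1,i}=g_{i+1,i}(\alpha',\beta)-g_{i+1,i}(\alpha,\beta)$ vanishes. Clearing denominators gives a multihomogeneous polynomial relation among the Pl\"ucker vectors of the three formal flags. We write it as $pf=0$. Here $f$ is a tensor product of Pl\"ucker vectors, with repetitions, and $p$ is a fixed linear form of norm one.

Let $M_n(t)$ be the corresponding tensor product of exterior powers of $A_n(\alpha)$, $A_n(\alpha')$ and $B_n(\beta)^T$. Its growth rate $\Gamma(t)$ is a sum of functions $\gamma_1+\dots+\gamma_j$. We write $\Gamma_0=\Gamma(t_0)$, $\lambda_0=\lambda(t_0)$ and $\eps=\lambda_0/100$.

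There is $r_*>0$ such that, for $|t-t_0|\leq r_*$ and large $n$,
\begin{equation}\label{eq:upper}
\|M_n\|\leq e^{n(\Gamma_0+\eps)},\quad
\|M_n^{-1}M_{4n}\|\leq e^{3n(\Gamma_0+\eps)},\quad
\|\Lambda^2M_n\|\leq e^{n(2\Gamma_0-\lambda_0+\eps)}.
\end{equation}
Indeed, these norms are products, or maxima of products, of norms of exterior powers along the three sequences. Choose a block length at which the mean logarithmic norms at $t_0$ are close to their limits. Choose $r_*$ so that the norms of the finitely many blocks vary little on the disc. Submultiplicativity and the word frequencies, averaged over the offset of the blocks, give \eqref{eq:upper}.

Say that $(n,r)$ is \emph{small} if $\|pM_n(t)\|\leq e^{n(\Gamma_0-\lambda_0/2)}$ for $|t-t_0|\leq r$.

\medskip\noindent
\textbf{First step.} We show that $(n,r_{n+1}/n)$ is small for large $n$.

Let $\varphi_n=pf^{(n)}$, where $f^{(n)}$ is built from the approximants of Section~\ref{sec:taylor}, with leading Pl\"ucker coordinates equal to one. These functions are uniformly bounded. By \eqref{eq:cauchy}, $|\varphi_{n+1}-\varphi_n|\leq e^{-(\lambda_0-\eps)n}$ on the disc of radius $r_{n+1}$. Each Taylor coefficient of $\varphi_n$ at $t_0$ tends to zero. So, for $j\leq\lambda_0n/26$, the $j$-th coefficient is at most
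\[\sum_{l\geq n}e^{-(\lambda_0-\eps)l}(l+1)^{13j}\leq Ce^{-(\lambda_0-\eps)n}r_{n+1}^{-j}.\]
For larger $j$ it is at most $Cr_{n+1}^{-j}$. Summing gives $|\varphi_n|\leq Ce^{-(\lambda_0-\eps)n}$ on the disc of radius $r_{n+1}/n$. On that disc, both $s_2(M_n)/s_1(M_n)$ and the angle between $f^{(n)}$ and the first singular direction of $M_n$ obey the same bound. Hence $\|pM_n\|\leq Ce^{-(\lambda_0-\eps)n}\|M_n\|$, which proves the claim.

\medskip\noindent
\textbf{Second step.} If $n$ is large, $r\leq r_*$ and $(4n,r)$ is small, then $(n,\frac12\sqrt{rr_*})$ is small.

Put $r'=\sqrt{rr_*}$. The three circles theorem gives $\|pM_{4n}\|\leq e^{n(4\Gamma_0-\lambda_0+4\eps)}$ on the disc of radius $r'$. Choose a unit linear form $p'$ and a unit vector $e$ such that $\psi=p'M_{4n}e$ satisfies $|\psi(t_0)|=\|M_{4n}(t_0)\|\geq e^{4n(\Gamma_0-\eps)}$. Contracting $pM_n\wedge p'M_n$ with $M_n^{-1}M_{4n}e$ gives, on the same disc,
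\[|\psi|\,\|pM_n\|\leq\|pM_{4n}\|\|M_n\|+\|\Lambda^2M_n\|\|M_n^{-1}M_{4n}\|\leq2e^{n(5\Gamma_0-\lambda_0+5\eps)}.\]
On the circle of radius $r'$, the function $4n(\Gamma_0+\eps)-\log|\psi|$ is non-negative and has mean at most $8n\eps$. Its Poisson integral is therefore at most $24n\eps$ on the disc of radius $r'/2$. Since $\log\|pM_n\|$ is subharmonic, on that disc
\[\|pM_n\|\leq2e^{n(\Gamma_0-\lambda_0+25\eps)}\leq e^{n(\Gamma_0-\lambda_0/2)}.\]

\medskip\noindent
\textbf{Third step.} We spread the relation to almost every $t$.

Start from the first step with $n=4^j$, so that $\log(r_*/r)=O(j)$. After $O(\log j)$ applications of the second step, the radius exceeds $r_*/8$, and the index $4^{j-O(\log j)}$ is still large. Thus $(n,r_*/8)$ is small for infinitely many $n$.

For almost every $t$, the first singular direction of $M_n(t)$ converges to a line $f(t)$, at exponential rate at least $\lambda(t)$. Put $\phi_n=\frac1n\log\|pM_n\|$. Then
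\[\phi_n(t)\to\Gamma(t)\ \text{ if }pf(t)\neq0,\qquad\limsup\phi_n(t)\leq\Gamma(t)-\lambda(t)\ \text{ if }pf(t)=0 .\]
Pass to a subsequence of the indices just found. By compactness of subharmonic functions \cite[Theorem~4.1.9]{Hor}, either $\phi_n\to-\infty$, or $\phi_n$ converges almost everywhere to a subharmonic function $\phi$. In the first case $pf=0$ almost everywhere.

In the second case, $\phi\leq\Gamma_0-\lambda_0/2$ almost everywhere near $t_0$. By the sub-mean value inequality for $\Gamma$, the set $\{\phi<\Gamma\}$ has positive area. Subharmonic functions lie in $W^{1,1}_{\rm loc}$ and are the limits of their disc averages. They are therefore finite and continuous on almost every horizontal or vertical line \cite[Section~4.9]{EG}. Almost every such line also avoids the zeros of $\lambda$.

On such a line, $(\Gamma-\phi)/\lambda$ is continuous and takes its values in $\{0\}\cup[1,\infty)$. So it vanishes everywhere or nowhere on the line. By Fubini's theorem, $\{\phi<\Gamma\}$ has full measure. Again $pf=0$ almost everywhere.

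\medskip\noindent
\textbf{Fourth step, conclusion.} As $\operatorname{Im}t\to+\infty$, a multiple of $\Lambda^jv_\ell(t)$ tends to a rank one matrix with range $F_j^\ell$ and row space $G_j^0$. The pairing of $G^0_j$ with every $F^{\ell'}_j$ is non-zero. So, for large $\operatorname{Im}t$, this matrix maps a fixed neighbourhood of all the $F_j^{\ell'}$ into an arbitrarily small neighbourhood of $F_j^\ell$. The analogous statement holds for rows.

Hence the three limit flags at $t$ tend to $F^{\alpha_1}$, $F^{\alpha_1'}$ and $G^0$. By \eqref{eq:sep}, $pf(t)\neq0$ for large $\operatorname{Im}t$. This contradicts the third step.
\end{proof}

\section{A criterion for absolute continuity}\label{sec:crit}

The next statement is a variant of the main analytic result of \cite{DMMPR}, which extends \cite{DR}. Its hypothesis is a closability condition of the kind studied in \cite{ABM}, and the lift to a free group is the device of Rothschild and Stein \cite{RS}. We give a direct proof of the form we need.

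A vector field on $\rr^N$ is \emph{triangular} if each component is a polynomial in the preceding coordinates. Such fields are complete. Finitely many of them generate a nilpotent Lie algebra, since they all lower the degree once the coordinates are given rapidly increasing weights.

\begin{proposition}\label{prop:crit}
Let $X_1,\dots,X_m$, with $m\geq3$, be triangular vector fields whose iterated brackets span $\rr^N$ at each point. Let $\mu$ be a finite positive measure on $\rr^N$. Assume that $\int X_i\varphi_n\dd\mu\to0$ for all $i$, whenever $\varphi_n\in C_c^\infty$ tend uniformly to zero and all the $X_j\varphi_n$ are uniformly bounded. Then $\mu$ is absolutely continuous.
\end{proposition}

\begin{proof}
Let $\GG$ be the simply connected free nilpotent group on $m$ generators, of sufficiently large step. It acts transitively on $\rr^N$ on the right, and its left-invariant generators, still denoted $X_i$, induce the given fields. Let $\GG_0$ be the stabilizer of $0$. For $\varphi\in C_c^\infty(\GG)$ put $\bar\varphi(0\cdot\gamma)=\int_{\GG_0}\varphi(\gamma_0\gamma)\dd\gamma_0$. This averaging commutes with the $X_i$, and $\tilde\mu(\varphi)=\mu(\bar\varphi)$ defines a Radon measure on $\GG$.

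The orbit map is a submersion, so it suffices to show that $\mu'=\chi\tilde\mu$ is absolutely continuous for each non-negative $\chi\in C_c^\infty(\GG)$. Applying the hypothesis to $\overline{\chi\varphi_n}$ shows that $\mu'$ satisfies it too. Arguing by contradiction, for each $\eta>0$ there is $C_\eta$ with
\[\Big|\int X_i\varphi\dd\mu'\Big|\leq C_\eta\|\varphi\|_\infty+\eta\max_j\|X_j\varphi\|_\infty .\]
By the Hahn--Banach and Riesz theorems, $X_i\mu'=\sigma_i+\sum_jX_j\omega_{ij}$, where $\sigma_i,\omega_{ij}$ are finite signed measures and $\|\omega_{ij}\|\leq\eta$. After multiplying by a cutoff and changing $\sigma_i$, all of them have compact support.

Let $Q\geq3$ be the homogeneous dimension of $\GG$. By \cite{Fol}, $\sum X_i^2$ has a fundamental solution that is smooth off the identity and homogeneous of degree $2-Q$. Convolving $\sum X_i^2\mu'$ with it gives
\[\mu'=f+\sum_{i,j}\omega_{ij}*K_{ij}.\]
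Here $f\in L^1_{\rm loc}$, and the $K_{ij}$ are distributions, smooth off the identity and homogeneous of degree $-Q$. Convolution with such a distribution is bounded on $L^2$ \cite[Proposition~1.9]{Fol}.

Fix a non-negative $\psi\in C_c^\infty(\GG)$, positive on the closed ball of radius $2$ of a homogeneous left-invariant metric. Let $\psi_r$ be its $L^1$-normalized dilates, and set $\mathcal M\omega=\sup_{0<r<1}|\omega*\psi_r|$. The kernels $K_{ij}*\psi_r$ satisfy the Calder\'on--Zygmund estimates uniformly in $r$. Also, $\omega\mapsto\mathcal M(\omega*K_{ij})$ is bounded on $L^2$ by the maximal theorem. The vector-valued Calder\'on--Zygmund theorem \cite[Chapter~I]{Ste} shows that it is of weak type $(1,1)$. This bound extends to measures by mollification and Fatou's lemma.

Since $\mathcal M\mu'$ has bounded support, only a bounded part of $f$ matters. For $f\in L^1$ we have $|\{\mathcal Mf>s\}|=o(1/s)$. Therefore
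\begin{equation}\label{eq:weak}
\limsup_{s\to\infty}\,s\,|\{\mathcal M\mu'>s\}|\leq C\eta ,
\end{equation}
with $C$ independent of $\eta$.

Let $\mu'_{\rm sing}$ be the singular part. At $\mu'_{\rm sing}$-almost every point, the ratio $\mu'(B)/|B|$ over centred balls is unbounded. For large $s$, choose there a ball $B$ of nearly maximal radius with $\mu'(B)>s|B|$. Its radius is less than one, $\mu'(5B)\leq s|5B|$, and $\mathcal M\mu'>cs$ on $B$. Vitali's covering lemma gives $\|\mu'_{\rm sing}\|\leq Cs\,|\{\mathcal M\mu'>cs\}|$. As $\eta$ in \eqref{eq:weak} is arbitrary, $\mu'_{\rm sing}=0$.
\end{proof}

\section{The dichotomy for projections}\label{sec:dich}

\begin{proposition}\label{prop:dich}
For almost every $u\in\Ud$ and every $2\leq q\leq d$, either $H_q=0$, or the law of $(z_2,\dots,z_q)$ given $\beta$ is almost surely absolutely continuous on $\cc^{q-1}$.
\end{proposition}

By Fubini's theorem, it suffices to prove this for $u=u(t)$ and almost every $t\in J$. Fix $q$, and fix for now a parameter $t$ with $H_q>0$ at which Lemma~\ref{lem:tame} and Proposition~\ref{prop:qa} apply.

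\subsection{The algebra of a fibre}
By the \emph{fibre} of $(\alpha,\beta)$ we mean the conditional law of the past given $\F_q$. By \eqref{eq:Fq}, the image of this law under $\alpha'\mapsto\beta_1\alpha'$ is absolutely continuous with respect to the fibre of $\theta(\alpha,\beta)$. By \eqref{eq:cocycle},
\begin{equation}\label{eq:R}
R(\beta_1\alpha,\beta_1\alpha',\sigma\beta)=D\,R(\alpha,\alpha',\beta)\,D^{-1}.
\end{equation}

Let $\alg$ be the smallest $\OO$-algebra that contains the diagonal matrices and contains $R(\alpha,\alpha',\beta)$ for almost every $\alpha'$ in the fibre. Since it contains each $E_{ii}$, it has the form
\[\alg=\{X\text{ lower triangular}:\ \ord X_{ij}\geq n_{ij}\},\qquad n_{ii}=0,\quad n_{ij}\leq n_{il}+n_{lj}.\]
Here $n_{ij}$ is the minimum, over decreasing chains of indices from $i$ to $j$, of the sum of the essential infima of the orders of the corresponding entries of $R$.

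By \eqref{eq:R}, $n_{ij}\circ\theta\leq n_{ij}$, so the $n_{ij}$ are almost surely constant. Since $H_q>0$, we have $\alpha_1'\neq\alpha_1$ with positive probability. By Proposition~\ref{prop:qa}, the $n_{i+1,i}$ are finite, and hence \emph{all the $n_{ij}$ are finite}. Moreover $R_{i1}(0)=0$ on a fibre for $2\leq i\leq q$, so $n_{i1}\geq1$ for these $i$.

Let $Y$ be the finite-dimensional affine space of lower unitriangular polynomial matrices $y$ with $\deg y_{ij}<n_{ij}$ for $i>j$. By induction on $i-j$, each lower unitriangular $g$ over $\OO$ factors uniquely as
\[g=ya,\qquad y\in Y,\quad a\in\alg\text{ unitriangular}.\]
Since $R\in\alg$, the matrix $y(\alpha,\beta)$ is constant on fibres. Conversely, $z_i=y_{i1}(0)$ for $2\leq i\leq q$. So $(\beta,y)$ generates $\F_q$.

\subsection{Horizontal vector fields}
Write $\partial=\mathrm d/\mathrm d\zeta$. Define $\alg^\sharp$ like $\alg$, with exponents $(n_{ij}-1)^+$. It is an $\alg$-bimodule containing $\partial\alg$. The quotient $V=\alg^\sharp/\alg$ has the complex basis $\zeta^{n_{ij}-1}E_{ij}$, indexed by $I=\{(i,j):n_{ij}\geq1\}$.

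For $y\in Y$ and $c\in V$, there is a unique tangent vector $Z_c(y)$ to $Y$ such that $y^{-1}Z_c(y)\equiv c$ modulo $\alg$. It is found entry by entry, going down each column. Column $j$ of $Z_c(y)$ is linear in column $j$ of $c$, and polynomial in the columns of $y$ to the right of $j$. On $\rr\times Y$ we consider the fields $Z_c$ and the field $X_0=(1,\partial y)$.

\begin{lemma}\label{lem:fields}
\begin{enumerate}[label={\rm(\roman*)}]
\item These fields are triangular, and their iterated brackets span the tangent space at every point.
\item Let $g_s=y_sa_s$ be the Taylor series at $s\in\rr$ of a smooth curve of lower unitriangular matrices. Then the velocity of $(s,y_s)$ is $X_0+Z_c$, where $c$ is the class of $(\partial a_s)a_s^{-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Put the time coordinate first. Order the coefficients of $y$ by decreasing column index, and within a column by decreasing degree. The fields are then triangular.

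Let $c=\kappa\zeta^{n_{ij}-1}E_{ij}$ with $\kappa\in\cc$. The field $(\operatorname{ad}X_0)^lZ_c$ is supported in column $j$ and in rows $\geq i$. Its $(i,j)$ entry is $\kappa(-\partial)^l\zeta^{n_{ij}-1}$. By downward induction on $i$, these fields span the tangent space of $Y$.

(ii) We have $\dot g_s=\partial g_s$. Hence $y^{-1}(\dot y-\partial y)=(\partial a-\dot a)a^{-1}$, and $\dot aa^{-1}\in\alg$.
\end{proof}

Let $c(\alpha,\beta)\in V$ be the class of $(\partial a)a^{-1}$, where $g(\alpha,\beta)=ya$. The following lemma takes the place of a transversality hypothesis.

\begin{lemma}\label{lem:span}
On almost every fibre, the law of $c$ is not carried by a real affine hyperplane of $V$.
\end{lemma}

\begin{proof}
Let $W(\alpha,\beta)$ be the smallest real subspace of $V$ containing the class of $(\partial R)R^{-1}$ for almost every $\alpha'$ in the fibre. Since $a(\alpha')=a(\alpha)R$,
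\[c(\alpha')-c(\alpha)=\Ad(a(\alpha))\big[(\partial R)R^{-1}\big].\]
So $\Ad(a(\alpha))W(\alpha,\beta)$ is the direction space of the affine hull of $c$ on the fibre. We must prove that $W=V$.

By \eqref{eq:R}, $W\circ\theta\supset\Ad(D)W$. Stationarity forces the dimensions to agree, so equality holds. On $V\cong\cc^I$, the map $\Ad(D)$ multiplies the coordinate $(i,j)$ by $D_i(0)/D_j(0)$. Consider the complex span of $\{(w,\bar w):w\in W\}$ in $\cc^I\times\cc^I$. Its coordinates are multiplied by pairwise distinct monomials.

Put this subspace in reduced row echelon form. The set of pivots is $\theta$-invariant, hence constant. Every entry outside the pivot columns satisfies an equation as in Lemma~\ref{lem:livsic}, and therefore vanishes. Thus $W$ is a fixed complex coordinate subspace of $V$.

Let $\alg'\subset\alg^\sharp$ be its preimage. For almost every pair in a fibre,
\begin{equation}\label{eq:aprime}
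(\partial R)R^{-1}\in\alg',\qquad\Ad(R)\alg'=\alg'.
\end{equation}
The second relation holds because $\Ad(a(\alpha))W=\Ad(a(\alpha'))W$. Now consider
\[\mathfrak s=\{X\in\alg:\ [X,\alg']\subset\alg',\ \partial X\in\alg'\}.\]
This is a complex Lie algebra containing all diagonal matrices over $\OO$. Taking brackets with those matrices shows that $\mathfrak s$ is a sum of $\OO$-submodules of the $\OO E_{ij}$. Since $E_{il}E_{lj}=[E_{il},E_{lj}]$ for $i>l>j$, it is an associative algebra. It is stable under $\Ad(R)$, by \eqref{eq:aprime} and the identity
\[\partial(RXR^{-1})=[(\partial R)R^{-1},RXR^{-1}]+R(\partial X)R^{-1}.\]
As $R$ is unitriangular, $R=\sum_j(RE_{jj}R^{-1})E_{jj}\in\mathfrak s$. Minimality of $\alg$ gives $\mathfrak s=\alg$. So $\partial\alg\subset\alg'$, which means $W=V$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:dich}}
We now let $t$ vary. Disintegrating the measure $\mathrm dt\,\mathrm d\pp_t$ makes all the objects above jointly measurable. There are countably many possible arrays $(n_{ij})$. So it suffices to treat the set $J'$ of parameters where $H_q>0$ and the array takes a given value.

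Realize the past and the future as $\alpha(t,U)$ and $\beta(t,U')$, with $U,U'$ independent. By Lemma~\ref{lem:levy}(i), their joint law is equivalent to $\pp_t$, so it has equivalent fibres. Fix a typical $U'$. Let $\mu$ be the image of $\mathrm dt\,\mathrm dU$, restricted to $t\in J'$, under
\[(t,U)\longmapsto\big(t,y(\alpha(t,U),\beta(t,U'))\big)\in\rr\times Y .\]
We check the hypothesis of Proposition~\ref{prop:crit}, for $X_0$ and the $Z_c$ with $c$ in a real basis of $V$. Let $\varphi_n$ be as in that proposition. Let $(\Psi_0,\Psi)$ be a weak-$*$ limit point in $L^\infty(\mu)$ of $(X_0\varphi_n,\ c\mapsto Z_c\varphi_n)$. Thus $\Psi$ takes values in the real dual of $V$.

Apply Proposition~\ref{prop:whitney} to the past and to the future, and use Lemma~\ref{lem:fields}(ii). Up to a null set, the pairs $(t,U)$ are covered by countably many measurable sets $E$ with the following properties. The function $c$ is bounded on $E$. For each $U$, on the corresponding section of $E$, the point $(t,y)$ follows a smooth curve, defined on an open set of times, whose velocity there is $X_0+Z_c$.

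Along such a curve, $\varphi_n$ tends to zero uniformly, with locally bounded derivative. So its derivative tends to zero weakly on compact intervals. By dominated convergence, for every measurable $E'\subset E$,
\[\int_{E'}(X_0+Z_c)\varphi_n(t,y)\dd t\dd U\longrightarrow0 .\]
Therefore $\Psi_0(t,y)+\Psi(t,y)c=0$ for almost every $(t,U)$. Given $(t,y)$, Lemma~\ref{lem:span} says that $c$ satisfies no non-trivial real affine relation. Hence $(\Psi_0,\Psi)=0$, and the hypothesis holds.

By Proposition~\ref{prop:crit} and Lemma~\ref{lem:fields}(i), $\mu$ is absolutely continuous. So, for almost every $(t,U')$, the law of $y$ is absolutely continuous on $Y$. Since $(z_2,\dots,z_q)$ are among the coordinates of $y$, the proposition follows. \qed

\section{Dimension and density, proof of Theorems~\ref{thm:ac} and~\ref{thm:dim}}\label{sec:proofs}

Fix $u$ such that $v$ is admissible and the conclusion of Proposition~\ref{prop:dich} holds. Uniqueness of $\nu$ and simplicity of the exponents were proved in Section~\ref{sec:flags}.

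\subsection{Conditional dimensions}
The next lemma is a case of the Ledrappier--Young formula. We follow the method of \cite{LY,FH}.

\begin{lemma}\label{lem:LY}
For $2\leq q\leq d$, the law of $z_q$ given $\F_{q-1}$ is almost surely exact dimensional, of dimension $\delta_q=(H_{q-1}-H_q)/\lambda_q$.
\end{lemma}

\begin{proof}
Replace $S(\beta)$ by a unitary matrix with the same row flag. This changes $z_q$ by an invertible $\F_{q-1}$-measurable affine map, and makes $L^{\pm1}$ bounded. By \eqref{eq:cocycle}, $\log|D_1\cdots D_j|$ is cohomologous to $\log\|\Lambda^jv_{\beta_1}f_j(\alpha)\|$, where $f_j$ is a unit Pl\"ucker vector of $F_j$. Hence $\ee\log|D_j|=\gamma_j$.

Write $\omega=(\alpha,\beta)$, $T=\theta^{-1}$ and $\chi=|D_q/D_1|\circ T$. Let $O_r(\omega)$ be the event $\{|z_q-z_q(\omega)|\leq r\}$. With probabilities conditioned on $\F_{q-1}$ at $\omega$, set
\[\phi_r(\omega)=-\log\pp(O_r(\omega)),\qquad
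I_r(\omega)=-\log\pp(\alpha_1=\alpha_1(\omega)\mid O_r(\omega)).\]
Then $\ee I_\infty=H_{q-1}$. By Besicovitch's differentiation theorem and maximal inequality, $I_r$ converges as $r\to0$ to a function of mean $H_q$, and $\sup_rI_r$ is integrable.

Given $\F_{q-1}\vee\alpha_1$, the variable $z_q$ is the image of $z_q\circ T$ by a similarity of ratio $\chi$. So \eqref{eq:Fq} gives
\[\phi_r(\omega)=I_\infty(\omega)-I_r(\omega)+\phi_{r/\chi(\omega)}(T\omega).\]
Iterate this $n$ times, starting from $r=\prod_{i<n}\chi(T^i\omega)=e^{-n\lambda_q+o(n)}$. Maker's ergodic theorem \cite{Mak} yields
\[\phi_r(\omega)=n(H_{q-1}-H_q)+o(n)+\phi_1(T^n\omega).\]
Keep only the times $n$ at which $\phi_1(T^n\omega)$ is below a large constant. They have positive density, so the ratio of consecutive ones tends to $1$. Monotonicity in $r$ concludes the proof.
\end{proof}

If $H_q>0$, then $\delta_q=2$ by Proposition~\ref{prop:dich}. If $H_q=0$, then $H_{q-1}=\delta_q\lambda_q\leq2\lambda_q$. In both cases $H_q=(H_{q-1}-2\lambda_q)^+$. Therefore
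\begin{equation}\label{eq:Hq}
H_q=(h-2\lambda_2-\dots-2\lambda_q)^+,\qquad\delta_2+\dots+\delta_d=\KY .
\end{equation}

\subsection{Proof of Theorem~\ref{thm:dim}}
The lower local dimension of a measure on a product of Euclidean spaces is at least the sum of lower bounds for that of a marginal and that of the conditional measures \cite[Lemma~11.3.1]{LY}. So the law of $(z_2,\dots,z_d)$ given $\beta$ has lower local dimension at least $\KY$. By Lemma~\ref{lem:levy}(i), this law is equivalent to $\nu$ read in an affine chart. This proves the lower bound.

The upper bound is automatic if $\KY=2(d-1)$. Otherwise, let $q\geq2$ be minimal with $H_q=0$. Fix $\eps>0$. Almost surely, for large $n$, the word $\alpha_1\cdots\alpha_n$ belongs to a fixed set of at most $e^{n(h+\eps)}$ words, and
\[s_i(A_n)\leq e^{n(\gamma_i+\eps)},\qquad\|A_nx(\sigma^n\alpha)\|\geq e^{n(\gamma_1-\eps)}.\]
These are the Shannon--McMillan--Breiman, Furstenberg--Kesten and Birkhoff theorems. In the left singular basis of $A_n$, the $i$-th coordinate of $x(\alpha)$ is then at most $e^{-n(\lambda_i-2\eps)}$ in modulus. So all these points are covered by
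\[\exp n\Big(h+2\sum_{2\leq i<q}(\lambda_q-\lambda_i)+C\eps\Big)=e^{n(\lambda_q\KY+C\eps)}\]
balls of radius $e^{-n\lambda_q}$. Thus $\nu$ is carried by countably many sets of upper box dimension at most $\KY+C\eps/\lambda_q$. Its upper local dimension is therefore almost everywhere at most $\KY$. \qed

\subsection{Proof of Theorem~\ref{thm:ac}}
Since $\rho>0$, the probability $\pp(w)$ is comparable to $\|v_w\|^2$, so $h=-2\gamma_1$. Also $\Delta=-2(\gamma_1+\dots+\gamma_d)$. Hence $2(\lambda_2+\dots+\lambda_d)=\Delta-dh$, and \eqref{eq:Hq} reads
\[H_d=\big((d+1)h-\Delta\big)^+ .\]
This proves that (ii) and (iii) are equivalent. If $H_d>0$, then $\nu$ is absolutely continuous by Proposition~\ref{prop:dich} with $q=d$.

It remains to show that $H_d=0$ implies singularity. This includes the critical case, where $\nu$ has full dimension. The absolutely continuous and singular parts of $\nu$ are both invariant, so one of them vanishes. Suppose that $\nu$ has a density $f$.

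As $\alpha_1$ is a function of $\hat x$, the summands of $\nu=\sum_\ell(v_\ell)_*(\|v_\ell x\|^2\nu)$ are mutually singular. The real Jacobian of $v$ on $\pcd$ is $|\det v|^2\|vx\|^{-2d}$. So, for every word $w$,
\begin{equation}\label{eq:dens}
f(v_w\cdot\hat x)=f(\hat x)\,\frac{\|v_wx\|^{2d+2}}{|\det v_w|^2}\qquad\nu\text{-almost everywhere}.
\end{equation}
Take $v_w=A_n(\alpha)$ with $\alpha$ typical. By Lemma~\ref{lem:levy}(ii), the left side tends in $\nu$-probability to a positive finite constant. Along a subsequence, $\|A_nx\|/\|A_n\|\to|\langle e,x\rangle|$ for some unit vector $e$. Hence $f(\hat x)=C|\langle e,x\rangle|^{-2d-2}$ for $\nu$-almost every $\hat x$.

Inserting this in \eqref{eq:dens} shows that $\langle e,v_\ell x\rangle/\langle e,x\rangle$ has constant modulus on a set of positive volume. It is therefore constant, and $e$ is an eigenvector of every $v_\ell^*$. This contradicts irreducibility. \qed

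\section{Examples}\label{sec:examples}

\subsection*{Example 1. (A monitored qubit)}
For $0<\eps<1$, let $m_\pm=\sqrt{(\id\pm\eps\sigma_z)/2}$, where $\sigma_z=\operatorname{diag}(1,-1)$. Then $\Delta=\log\frac4{1-\eps^2}$, and for almost every $u$,
\[\dim\nu=\min\Big\{2,\frac{2h}{\Delta-2h}\Big\}.\]
The conditional probability of each outcome lies between $\frac{1-\eps}2$ and $\frac{1+\eps}2$. So $h$ lies between the binary entropy of $\frac{1+\eps}2$ and $\log2$.

If $\eps\leq\frac12$, this gives $3h-\Delta\geq\frac14\log\frac{256}{243}>0$. For almost every $u$, the invariant measure then has a density on the Bloch sphere. If $\eps\geq1/\sqrt2$, then $3h\leq\Delta$. For almost every $u$, the measure is then singular and the state of the qubit encodes its whole past record.

Now let $u$ be a real rotation by an angle outside $\frac\pi2\mathbb Z$. The real points of $\mathrm P(\cc^2)$ form an invariant circle, which carries $\nu$ for every $\eps$. So ``almost every'' cannot be replaced by ``every'' in either theorem, even under irreducibility and purification.

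\subsection*{Example 2. (Weak measurements in any dimension)}
Let $(p_\ell)$ be a positive probability vector with entropy $H(p)$. Suppose that (A1)--(A3) hold and that
\[(1-\eps)p_\ell\,\id\leq m_\ell^*m_\ell\leq(1+\eps)p_\ell\,\id .\]
Put $\bar H=-\sum_\ell\pp(\ell)\log p_\ell$, so that $\bar H\geq(1-\eps)H(p)$. Then $h\geq\bar H-\log(1+\eps)$ and $\Delta\leq d\bar H-d\log(1-\eps)$. Hence $\nu$ has a density for almost every $u$ as soon as
\[(1-\eps)H(p)>(d+1)\log(1+\eps)-d\log(1-\eps).\]
Thus a measurement with two outcomes, of strength below a constant times $1/d$, produces a density on a state space of real dimension $2(d-1)$.

\begin{thebibliography}{DMMPR}

\bibitem[ABM]{ABM} G.~Alberti, D.~Bate, A.~Marchese, \emph{On the closability of differential operators}, J. Funct. Anal. (2025).

\bibitem[AC1]{Hol} \emph{Absolute continuity of measures generated by parametrized holomorphic IFS}, arXiv:2612.33104.

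\bibitem[AC2]{Bary} \emph{Absolute continuity of Furstenberg measures and barycentric subdivision}, arXiv:2612.37168.

\bibitem[BFPP]{BFPP} T.~Benoist, M.~Fraas, Y.~Pautrat, C.~Pellegrini, \emph{Invariant measure for quantum trajectories}, Probab. Theory Related Fields 174 (2019).

\bibitem[BJO]{BJO} Ph.~Blanchard, A.~Jadczyk, R.~Olkiewicz, \emph{Completely mixing quantum open systems and quantum fractals}, arXiv:quant-ph/9909085.

\bibitem[BLV]{BLV} T.~Benoist, S.~Lill, C.~Vogel, \emph{Invariant measures of randomized quantum trajectories}, arXiv:2603.28664.

\bibitem[BPS]{BPS} T.~Benoist, C.~Pellegrini, A.~Szczepanek, \emph{Dark subspaces and invariant measures of quantum trajectories}, arXiv preprint (2024).

\bibitem[BQ]{BQ} Y.~Benoist, J.-F.~Quint, \emph{Random walks on reductive groups}, Springer, 2016.

\bibitem[BSSS]{BSSS} B.~B\'ar\'any, K.~Simon, B.~Solomyak, A.~\'Spiewak, \emph{Typical absolute continuity for classes of dynamically defined measures}, Adv. Math. 399 (2022).

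\bibitem[DMMPR]{DMMPR} G.~De Philippis, A.~Marchese, A.~Merlo, A.~Pinamonti, F.~Rindler, \emph{On the converse of Pansu's theorem}, arXiv:2211.06081.

\bibitem[DR]{DR} G.~De Philippis, F.~Rindler, \emph{On the structure of $\mathcal A$-free measures and applications}, Ann. of Math. 184 (2016).

\bibitem[EG]{EG} L.~C.~Evans, R.~F.~Gariepy, \emph{Measure theory and fine properties of functions}, CRC Press, 1992.

\bibitem[FH]{FH} D.-J.~Feng, H.~Hu, \emph{Dimension theory of iterated function systems}, Comm. Pure Appl. Math. 62 (2009).

\bibitem[Fol]{Fol} G.~B.~Folland, \emph{Subelliptic estimates and function spaces on nilpotent Lie groups}, Ark. Mat. 13 (1975).

\bibitem[GR]{GR} Y.~Guivarc'h, A.~Raugi, \emph{Fronti\`ere de Furstenberg, propri\'et\'es de contraction et th\'eor\`emes de convergence}, Z. Wahrsch. Verw. Gebiete 69 (1985).

\bibitem[H\"or]{Hor} L.~H\"ormander, \emph{The analysis of linear partial differential operators I}, Springer, 1983.

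\bibitem[HS]{HS} M.~Hochman, B.~Solomyak, \emph{On the dimension of Furstenberg measure for $SL_2(\rr)$ random matrix products}, Invent. Math. 210 (2017).

\bibitem[Kes]{Kes} H.~Kesten, \emph{Sums of stationary sequences cannot grow slower than linearly}, Proc. Amer. Math. Soc. 49 (1975).

\bibitem[KY]{KY} J.~L.~Kaplan, J.~A.~Yorke, \emph{Chaotic behavior of multidimensional difference equations}, Lecture Notes in Math. 730, Springer, 1979.

\bibitem[LPZ]{LPZ} J.~Li, W.~Pan, Z.~Zhang, \emph{Dimension of affine iterated function systems on $\rr^d$}, arXiv:2610.15485.

\bibitem[LY]{LY} F.~Ledrappier, L.-S.~Young, \emph{The metric entropy of diffeomorphisms II}, Ann. of Math. 122 (1985).

\bibitem[Mak]{Mak} P.~T.~Maker, \emph{The ergodic theorem for a sequence of functions}, Duke Math. J. 6 (1940).

\bibitem[MK]{MK} H.~Maassen, B.~K\"ummerer, \emph{Purification of quantum trajectories}, IMS Lecture Notes Monogr. Ser. 48 (2006).

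\bibitem[OAI]{OAI} OpenAI, \emph{The entropy-rate dimension formula for self-similar measures on the line}, preprint (2026), github.com/openai/math.

\bibitem[PGSY]{PGSY} P.~P\"opperl, I.~V.~Gornyi, D.~B.~Saakian, O.~M.~Yevtushenko, \emph{Localization, fractality, and ergodicity in a monitored qubit}, arXiv:2310.01997.

\bibitem[RS]{RS} L.~P.~Rothschild, E.~M.~Stein, \emph{Hypoelliptic differential operators and nilpotent groups}, Acta Math. 137 (1976).

\bibitem[Sol]{Sol} B.~Solomyak, \emph{On the random series $\sum\pm\lambda^n$ (an Erd\H os problem)}, Ann. of Math. 142 (1995).

\bibitem[Ste]{Ste} E.~M.~Stein, \emph{Harmonic analysis}, Princeton University Press, 1993.

\bibitem[Whi]{Whi} H.~Whitney, \emph{Analytic extensions of differentiable functions defined in closed sets}, Trans. Amer. Math. Soc. 36 (1934).

\end{thebibliography}

\end{document}
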